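\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Hb}{H_b}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal T_M}
\newcommand{\tG}{\widetilde{\mathcal T}_M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
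\newcommand{\cO}{\mathcal O}
\newcommand{\bS}{\mathbf S}
\newcommand{\bI}{\mathbf I}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title[Measure-preserving homeomorphisms and the fundamental group]
{Bounded cohomology of measure-preserving homeomorphism groups and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed, connected smooth manifold of dimension $n\ge3$,
$n\ne4$, with a good measure $\mu$. In every degree, we identify the
bounded cohomology of $\Homeo_0(M,\mu)$ with the cohomology of an explicit
complex built from $\pi_1(M)$ alone. The isomorphism is a nonlinear version
of the transfer map. In particular, $\Homeo_0(M,\mu)$ is boundedly acyclic
when $\pi_1(M)$ is amenable, as for spheres and tori. For hyperbolic $M$ we
find a class of degree three that no product transfer produces.
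\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Bounded cohomology entered geometry through Gromov's work \cite{Gromov}.
It is hard to compute in all degrees, but this has been done for several
large transformation groups. Examples are the homeomorphism groups of $\R^n$
with compact support \cite{MM} and without it \cite{FMN}, the homeomorphism
group of the circle \cite{MN}, and the diffeomorphism groups of
high-dimensional spheres \cite{Zhou}. These arguments rely on compressing
supports, which a finite invariant measure forbids.

For measure-preserving groups the known results give lower bounds.
Gambaudo--Ghys \cite{GG} and Polterovich \cite{Polterovich} obtained
quasimorphisms by averaging over trajectories. Brandenbursky--Marcinkowski
\cite{BM} extended this to a transfer map from the bounded cohomology of
$\pi_1(M)$, which was developed further by Kimura \cite{Kimura} and Nitsche
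\cite{Nitsche}. Using transfers from powers of $\pi_1(M)$ and from braid
groups, Brandenbursky \cite{B1,B2} proved infinite-dimensionality in every
degree $d\ge2$ for many manifolds, including all closed hyperbolic ones.
These papers leave open whether there are other classes. In dimension at
least three they give no information if $M$ is simply connected. In this
paper we describe all classes, in every degree.

Let $M$ be a closed, connected smooth manifold of dimension $n\ge2$, not
necessarily orientable. Let $\mu$ be a Borel probability measure on $M$
which is \emph{good}, that is, has full support and no atoms. Put
$\pi=\pi_1(M)$, and let $\cG=\Homeo_0(M,\mu)$ be the identity component of
the group of homeomorphisms preserving $\mu$. We regard $\cG$ as a discrete
group and use trivial real coefficients.

Let $\tG$ be the group of lifts of elements of $\cG$ to the universal cover
$\widetilde M$ obtained by lifting isotopies from the identity. The kernel
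of $\tG\to\cG$ is central in $\pi$, so $\Hb^d(\tG)=\Hb^d(\cG)$. A
relatively compact Borel fundamental domain identifies $\widetilde M$ with
$M\times\pi$. The trajectory cocycle $\gamma$ is defined by
$$
g(x,\alpha)=(gx,\gamma(g,x)\alpha)\qquad(g\in\tG),
$$
and each function $\gamma(g,\cdot)$ takes finitely many values.

Let $\cP_d(\pi)$ be the set of finitely supported probability measures on
$\pi^{d+1}/\pi$, where $\pi$ acts diagonally on the right. Deleting
coordinates gives face maps $\cP_{d+1}(\pi)\to\cP_d(\pi)$. Denote by
$PH_b^d(\pi)$ the cohomology of the complex $\ell^\infty(\cP_\bullet(\pi))$
of \emph{all} bounded functions on these sets. For $g_0,\ldots,g_d\in\tG$,
let $\operatorname{law}(g_0,\ldots,g_d)\in\cP_d(\pi)$ be the image of $\mu$
under $x\mapsto[\gamma(g_0,x),\ldots,\gamma(g_d,x)]$. Composition with
$\operatorname{law}$ is a cochain map. It induces the \emph{nonlinear
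transfer}
$$
\Theta^d:PH_b^d(\pi)\longrightarrow\Hb^d(\cG).
$$
The transfer of \cite{BM} corresponds to the linear functions
$\nu\mapsto\int c\dd\nu$. The product transfers
$\Gamma_{b,k}^d:\Hb^d(\pi^k)\to\Hb^d(\cG)$ of \cite{B1,B2} correspond to the
polynomials $\nu\mapsto\int c\dd\nu^{\otimes k}$.

\begin{theorem}\label{thm:main}
Let $M$ be a closed, connected smooth manifold of dimension $n\ge2$ with a
good measure $\mu$. Then $\Theta^d$ is injective for every $d$. If $n\ge3$
and $n\ne4$, then for every $d$ it is an isomorphism
$$
PH_b^d(\pi_1(M))\cong\Hb^d(\Homeo_0(M,\mu)).
$$
\end{theorem}

In these dimensions the bounded cohomology of $\cG$ therefore depends only
on the fundamental group. Surjectivity fails for $S^2$ by \cite{B1}. We do
not know whether it holds in dimension four.

\begin{corollary}\label{cor:main}
Let $n\ge3$ and $n\ne4$.
\begin{enumerate}[label=\textup{(\roman*)}]
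\item If $\pi_1(M)$ is amenable, then $\Hb^d(\Homeo_0(M,\mu))=0$ for all
$d\ge1$. This applies to $S^n$, to $T^n$, and to all simply connected $M$.
\item For every $M$, the transfer
$\Gamma_{b,1}^2:\Hb^2(\pi_1(M))\to\Hb^2(\Homeo_0(M,\mu))$ is an isomorphism.
\end{enumerate}
\end{corollary}

Nonlinear functions are needed as soon as the degree is three.

\begin{theorem}\label{thm:entropy}
Let $n\ge2$, and suppose that $\pi_1(M)$ contains a hyperbolically embedded
free group of rank two. Then $\Hb^3(\Homeo_0(M,\mu))$ is not spanned by the
images of the product transfers $\Gamma_{b,k}^3$, $k\ge1$.
\end{theorem}

The hypothesis holds for all closed hyperbolic manifolds
\cite[Theorem~6.14]{DGO}.

To prove Theorem~\ref{thm:main}, we compare $\tG$ with a group $W$ of
measurable transformations of $\widetilde M$. In Section~\ref{sec:model} we
show that the automorphism group of a nonatomic standard probability space
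is boundedly acyclic, and deduce that $\Hb^d(W)=PH_b^d(\pi)$. By a Lusin
theorem, $\tG$ is dense in $W$. Hence the ultrapowers of the two groups
agree modulo the elements that move a set of infinitesimal measure.

It remains to show that these infinitesimal elements form a boundedly
acyclic group. In Section~\ref{sec:small} we treat isotopies with small
compact support, by induction on the degree and on the indices of handles.
The geometric step is modeled on the factorizations of diffeomorphisms due
to Burago--Ivanov--Polterovich \cite{BIP} and Tsuboi \cite{Tsuboi}. We carry
it out equivariantly along the Cayley tree of a free group. This is where
dimension four is excluded. In Section~\ref{sec:onto} we treat germs along
Cantor sets and finish the proof. Section~\ref{sec:low} contains the proofs
of Corollary~\ref{cor:main} and Theorem~\ref{thm:entropy}.

\section{Preliminaries}\label{sec:prelim}

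\emph{Acyclic classes of groups.}
A group $K$ is \emph{$d$-acyclic} if $\Hb^q(K)=0$ for $1\le q\le d$, and
\emph{acyclic} if this holds for all $d$. These words always refer to
bounded cohomology. Every group is $1$-acyclic. A class of groups is
$d$-acyclic, or acyclic, if every unrestricted direct product of its members
is. For an ultrafilter $\omega$, a bounded cochain $c$ on $K$ extends to the
ultrapower $K^\omega$ by $c^\omega=\lim_\omega c$, and this extension
commutes with $\delta$. We use two elementary principles.

\begin{enumerate}
\item[(U)] Suppose that a class of homomorphisms $f$ is closed under
countable products, and that each $f$ induces zero on $\Hb^q$. Then there is
a constant $C$ such that $f^*c$ has a primitive of norm at most $C\norm c$,
for every $f$ and every bounded $q$-cocycle $c$.
\item[(L)] Suppose that a bounded cocycle on a directed colimit
$\varinjlim K_i$ has primitives of uniformly bounded norm on the groups
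$K_i$. Then its class is zero.
\end{enumerate}

If (U) failed, there would be $f_l$ and $c_l$ with $\norm{c_l}\le1$ such
that $f_l^*c_l$ has no primitive of norm less than $4^l$. The pullback of
$\sum_l2^{-l}\operatorname{pr}_l^*c_l$ by $\prod f_l$ would then have no
bounded primitive. For (L), take the limit of the primitives along an
ultrafilter containing the tails of the index set.

A group has \emph{commuting $\Z$-conjugates} if for each finitely generated
subgroup $A$ there is an element $t$ with $[A,t^iAt^{-i}]=1$ for all
$i\ge1$. It has \emph{commuting $\Z/2$-conjugates} if instead there is $t$
with $t^2=1$ and $[A,tAt]=1$. Each property passes to products and implies
acyclicity \cite[Theorem~1.3]{CFLM}. So each defines an acyclic class.

\emph{Actions on semisimplicial sets.}
Let $K$ act on a semisimplicial set $Y$ with finitely many orbits of
vertices. Let $H_K^d(Y)$ be the total cohomology of the double complex
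$C_b^q(K;\ell^\infty(Y_p))$. Its two spectral sequences and Shapiro's lemma
give the following standard facts; compare \cite[Section~12]{Monod} and
\cite[Section~3]{MN}.

\begin{enumerate}
\item[(S1)] If the augmented complex $\ell^\infty(Y_\bullet)$ is exact in
degrees less than $d$, then $\Hb^d(K)\to H_K^d(Y)$ is injective. If the
complex is exact in all degrees, this map is bijective.
\item[(S2)] Suppose that all stabilizers are $(d-1)$-acyclic, with a common
bound for primitives as in (U). Then the sequence
$$
0\to H^d(\ell^\infty(Y_\bullet/K))\to H_K^d(Y)\to
\bigoplus_{y\in Y_0/K}\Hb^d(K_y)
$$
is exact.
\end{enumerate}

In particular, let $N$ be a $(d-1)$-acyclic normal subgroup of $K$. Taking
$Y_p=(K/N)^{p+1}$ gives the exact sequence
\begin{equation}\label{eq:exact}
0\to\Hb^d(K/N)\to\Hb^d(K)\to\Hb^d(N).
\end{equation}

We say that $K$ is \emph{$d$-covered} by a class $\mathcal C$ if, for every
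finite $E\subset K$, there are subgroups $H_0,\ldots,H_d$ with the following
two properties. Each intersection $H_J=\bigcap_{i\in J}H_i$ with
$J\ne\emptyset$ belongs to $\mathcal C$, and
$$
g_0H_0\cap\cdots\cap g_dH_d\ne\emptyset\qquad(g_0,\ldots,g_d\in E).
$$
This is a variant of the generic relations of Monod--Nariman \cite{MN}.

\begin{lemma}\label{lem:classes}
If $\mathcal C$ is a $d$-acyclic class, then so are the following classes:
\begin{enumerate}[label=\textup{(\alph*)}]
\item directed colimits of products of members of $\mathcal C$, which
include ultraproducts;
\item groups with a normal subgroup in $\mathcal C$ and abelian quotient;
\item groups that are $d$-covered by $\mathcal C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\mathcal C$ is closed under products. Then so are the
three classes, and it suffices to treat one group $K$. Part (a) follows from
(U) and (L), and part (b) from \eqref{eq:exact}.

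For (c), take an ultrafilter $\omega$ on the finite subsets $E$ that contains
the tails. Replace the subgroups $H_i$ by their ultraproducts in $K^\omega$.
The groups $H_J$ are $d$-acyclic by (a), and the coset condition now holds
for all $g_i\in K$. Put
$$
Y_p=\coprod_{|J|=p+1}K^J,\qquad Y'_p=\coprod_{|J|=p+1}K^\omega/H_J.
$$
The map $(g_i)_{i\in J}\mapsto\bigcap_{i\in J}g_iH_i$ is a $K$-equivariant
semisimplicial map $Y\to Y'$. Let $1\le q\le d$. The quotient $Y'/K^\omega$
is a simplex, so $H^q_{K^\omega}(Y')=0$ by (S2). The set $Y$ is the join of
$d+1$ copies of $K$. Its augmented $\ell^1$-chain complex is a tensor
product of $d+1$ split surjections $\ell^1(K)\to\R$, so it is split exact
below degree $d$. By (S1), $\Hb^q(K)$ injects into $H_K^q(Y)$. Hence the
restriction $\Hb^q(K^\omega)\to\Hb^q(K)$ is zero. It is also onto, because
$c^\omega$ restricts to $c$.
\end{proof}

\emph{Dense subgroups.}
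In degree two the next lemma is due to Bouarich \cite{Bouarich}. We need it
in all degrees, so we include a proof. It uses a convex form of Ellis's
theory of minimal ideals \cite{Ellis}.

\begin{lemma}\label{lem:epi}
If $p:F\to K$ is onto, then $p^*:\Hb^d(K)\to\Hb^d(F)$ is injective.
\end{lemma}
\begin{proof}
For $g\in K$, let $\mathcal M_g$ be the compact convex set of means on $F$
concentrated on $p^{-1}(g)$. The convolution
$(\alpha\beta)(f)=\int\!\int f(xy)\dd\beta(y)\dd\alpha(x)$ is associative.
It is affine and continuous in $\alpha$, and
$\mathcal M_g\mathcal M_h\subset\mathcal M_{gh}$.

Choose a minimal nonempty compact convex left ideal $\mathcal L$ of
$\mathcal M_1$, and choose $u\in\mathcal L$. The set
$\{\alpha\in\mathcal L:\alpha\beta=\alpha\}$ is nonempty for each
$\beta\in\mathcal L$, by the Markov--Kakutani theorem. It is a compact convex
left ideal, so it equals $\mathcal L$. Thus $u\mathcal M_1u=\{u\}$. If
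$\alpha,\alpha'\in u\mathcal M_gu$ and $\beta\in u\mathcal M_{g^{-1}}u$, then
$\alpha=\alpha\beta\alpha'=\alpha'$. So $u\mathcal M_gu$ consists of a single
mean $m_g$, and $m_gm_h=m_{gh}$. On inhomogeneous cochains, the formula
$$
(\sigma b)(g_1,\ldots,g_q)=\int\cdots\int b(x_1,\ldots,x_q)
\dd m_{g_q}(x_q)\cdots\dd m_{g_1}(x_1)
$$
therefore defines a cochain map with $\sigma p^*=\operatorname{id}$.
\end{proof}

Fix a nonprincipal ultrafilter $\omega$ on $\N$. For a group $K$ with a
conjugation-invariant norm, let $\bI(K)$ be the normal subgroup of $K^\omega$
defined by $\lim_\omega\norm{g_k}=0$.

\begin{lemma}\label{lem:dense}
Let $K'$ be a dense subgroup of $K$. If $\bI(K)$ is acyclic, then restriction
$\Hb^d(K)\to\Hb^d(K')$ is injective. If $\bI(K')$ is also acyclic, it is
bijective.
\end{lemma}
\begin{proof}
By density, $(K')^\omega/\bI(K')=K^\omega/\bI(K)$. So \eqref{eq:exact} and
Lemma~\ref{lem:epi} give both assertions for
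$\Hb^d(K^\omega)\to\Hb^d((K')^\omega)$. The map in the statement is a retract
of this one, by $c\mapsto c^\omega$ and restriction.
\end{proof}

\emph{Homeomorphisms and measures.}
Let $O$ be a smooth $n$-manifold without boundary. Denote by $\cH(O)$ the
group of time-one maps of compactly supported isotopies of $O$, and by
$\cD(O)$ its smooth counterpart. Let $G(O)\le\cH(O)$ be the subgroup
preserving $\mu$; the isotopy need not preserve $\mu$. By \cite{Fathi},
$G(M)=\cG$. We use the following classical facts.

\begin{enumerate}
\item[(H1)] Let $O$ be connected. Two good measures of the same finite mass
that agree outside a compact set are related by an element of $\cH(O)$; see
\cite{OU} and \cite[Theorem~3.1]{Fathi}.
\item[(H2)] Let $N$ be a finite disjoint union of closed smooth balls in an
open ball $B$. An embedding of a neighborhood of $N$ into $B$ that preserves
orientation and measure agrees near $N$ with an element of $G(B)$.
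\item[(H3)] Let $A,A'\subset O$ be disjoint closed sets. A homeomorphism
supported in a given compact set and sufficiently close to the identity lies
in $\cH(O\setminus A)\,\cH(O\setminus A')$ \cite{EK}.
\item[(H4)] If $n\ne4$, every element of $\cH(O)$ is a uniform limit of
elements of $\cD(O)$ supported in a common compact set.
\end{enumerate}

We need (H2) only for $n\ne4$. It follows from the annulus theorem
\cite{Moise,Kirby} and from (H1) applied to $B\setminus N$. For (H4),
fragmentation \cite{EK} reduces to a homeomorphism supported in a ball. It is
approximated by diffeomorphisms $f$ supported in that ball; see
\cite{Munkres} and \cite[Lemma~2]{Muller}. Composing $f$ with the inverse of
a very small rescaled copy of $f$ gives an element of $\cD(O)$.

By (H1), from now on $\mu$ is given by a smooth positive density. Recall also
that a closed set of topological dimension at most $n-2$ does not separate a
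connected $n$-manifold.

\section{Proof of injectivity in Theorem 1}\label{sec:model}

\emph{A Cantor set.}
Let $X_0$ be a point. Given $X_l$, let $\Lambda_l$ be its symmetric group,
and put
$$
X_{l+1}=X_l\times\Lambda_l\times\{1,\ldots,2|\Lambda_l|\}.
$$
The free action $\sigma(x,\tau,i)=(\sigma x,\sigma\tau,i)$ embeds $\Lambda_l$
in $\Lambda_{l+1}$, as in Hall's construction \cite{Hall}. Let
$X=\varprojlim X_l$, with projections $\xi_l:X\to X_l$ and uniform measure
$\lambda$. Let $\mathcal A$ be the group of homeomorphisms of $X$ preserving
$\lambda$. It contains every $\Lambda_l$.

\begin{lemma}\label{lem:cantor}
Every power of $\mathcal A$ is acyclic.
\end{lemma}
\begin{proof}
We show that $\mathcal A$ is $d$-covered by groups with commuting
$\Z/2$-conjugates, for every $d$. Let $E\subset\mathcal A$ be finite. Choose
integers $a_j$ and $b_j=a_j+j$, for $j\ge1$, with $a_{j+1}>b_j$ so large that
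$\xi_{b_j}g^{-1}g'$ factors through $X_{a_{j+1}}$ for all $g,g'\in E$. For an
infinite set $S\subset\N$ and $r\ge0$, put
$$
K_S^r=\{g\in\mathcal A:\ \xi_{b_j}g\in\Lambda_{a_j+r}\,\xi_{b_j}
\text{ for all }j\in S,\ j>r\}.
$$
These groups increase with $r$. Their unions $K_S$ satisfy
$K_S\cap K_{S'}=K_{S\cup S'}$. Take $H_i=K_{S_i}$, where $S_i$ is the residue
class of $i$ modulo $d+1$.

Let $g_0,\ldots,g_d\in E$, and extend this sequence periodically. Put
$\sigma_1=1$, and choose $\sigma_{j+1}\in\Lambda_{a_{j+1}}$ with
$$
\xi_{b_j}g_j^{-1}g_{j+1}\sigma_{j+1}=\sigma_j\xi_{b_j}.
$$
This is possible because $\xi_{b_j}g_j^{-1}g_{j+1}$ and $\sigma_j\xi_{b_j}$
induce maps $X_{a_{j+1}}\to X_{b_j}$ whose fibers all have the same size.
The maps $\sigma_j^{-1}\xi_{b_j}g_j^{-1}$ are compatible with the
projections, preserve measure, and separate points. Hence they are the
coordinates $\xi_{b_j}v^{-1}$ of the inverse of some $v\in\mathcal A$. Then
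$\xi_{b_j}g_j^{-1}v=\sigma_j\xi_{b_j}$, so $v\in g_iH_i$ for all $i$.

Now let $A=K_S^r$. We extend its action on $X$ to an action of $A\wr\Z/2$ in
which the generator of $\Z/2$ lies in $K_S^{r+1}$. This will show that $K_S$
has commuting $\Z/2$-conjugates. For $j\in S$ with $j>r$, put $l=a_j+r$. Let
$A_j\le\Lambda_l$ be the image of $A$, and view it as the first factor of
$B_j=A_j\wr\Z/2$. We construct actions of $B_j$ on $X_{l+1}$, and hence on
$X_{b_j}$, by induction on $j$.

Let $Y=X_{b_{j'}}$ for the preceding index $j'$, or a point if there is none.
Then $B_j$ acts on $Y$ through $B_{j'}$. The fibers of $X_{l+1}\to Y$ have a
common size $f$, which is divisible by $2|\Lambda_l|^2$ and hence by $|B_j|$.
Both $X_{l+1}$ and $Y\times B_j\times\{1,\ldots,f/|B_j|\}$ are free
$A_j$-sets over $Y$ with fibers of size $f$. They are therefore isomorphic
over $Y$. Transport the diagonal action of $B_j$ from the second set to the
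first. The resulting actions are compatible with the projections, and their
limit is the required action. Lemma~\ref{lem:classes}(c) finishes the proof.
\end{proof}

\emph{The measurable model.}
Let $\Aut$ be the group of measure-preserving automorphisms of a nonatomic
standard probability space, modulo null sets. The norm of an element is the
measure of the set of points that it moves.

\begin{proposition}\label{prop:aut}
Every power of $\Aut$ is acyclic.
\end{proposition}
\begin{proof}
We first check that $\mathcal A$ is dense in $\Aut=\Aut(X,\lambda)$. Fix
$T\in\Aut$ and $\eps>0$. Consider pairs of finite clopen partitions
$(A_i),(B_i)$ such that $\lambda(A_i)=\lambda(B_i)$ and
$\sum\lambda(TA_i\cap B_i)>1-\eps$. The trivial partitions form such a pair.
Let $(A_{il})$ be a clopen refinement of $(A_i)$. Enlarge the sets
$TA_{il}\cap B_i$ to a measurable partition of $B_i$ with masses
$\lambda(A_{il})$, and approximate it by a clopen partition with the same
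masses. This gives a finer pair of the same kind. Refining the two sides
alternately, we obtain in the limit $g\in\mathcal A$ with
$\lambda\{g\ne T\}\le\eps$.

Give $\Aut^I$ the supremum norm, so that $\mathcal A^I$ is dense in it. A
finitely generated subgroup of $\bI(\Aut^I)$ is supported on sets whose
measures tend to zero uniformly. Exchanging these sets with disjoint ones
shows that $\bI(\Aut^I)$ has commuting $\Z/2$-conjugates. Now apply
Lemmas~\ref{lem:dense} and~\ref{lem:cantor}.
\end{proof}

Let $L$ be the group of measurable functions $M\to\pi$ with finite image,
modulo null sets. Let $W=L\rtimes\Aut(M,\mu)$ be the group of maps
$$
w(x,\alpha)=(T_wx,f_w(x)\alpha),\qquad T_w\in\Aut(M,\mu),\ f_w\in L.
$$
It contains $\tG$, and $\operatorname{law}$ is defined on it by the same
formula. We give $W$ the conjugation-invariant norm
$\norm w=\mu\{x:w(x,1)\ne(x,1)\}$.

\begin{lemma}\label{lem:model}
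The map $\operatorname{law}$ induces an isomorphism
$PH_b^d(\pi)\cong\Hb^d(W)$. The subgroup $\tG$ is dense in $W$.
\end{lemma}
\begin{proof}
The group $W$ acts transitively on $L$ from the right, by
$f\cdot w=(f\circ T_w)f_w$. Put $Y_p=L^{p+1}$. Every simplex can be moved to
one of the form $(1,f_1,\ldots,f_p)$. Two such simplices lie in the same orbit
exactly when they have the same distribution. Thus $Y_p/W=\cP_p(\pi)$. The
stabilizer of such a simplex is the product of the automorphism groups of the
level sets of $(f_1,\ldots,f_p)$. The first assertion now follows from (S1),
(S2), (U) and Proposition~\ref{prop:aut}.

Let $\Omega$ be the closure of $\tG$, a subgroup of $W$. By the
measure-preserving Lusin theorem \cite{White,AP}, an automorphism of a closed
ball of dimension at least two agrees, outside a set of arbitrarily small
measure, with a measure-preserving homeomorphism fixing the boundary. So
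$\Omega$ contains the sheet-preserving lift of each automorphism of a ball
in $M$.

Call an involution $w\in W$ a transposition if it exchanges the fibers over
two disjoint sets $A,A'$ and is the identity elsewhere. We claim that
$w\in\Omega$. After cutting $A$ into finitely many pieces, we may assume that
$w$ carries a lift of $A$ inside one lifted ball into another lifted ball.
Join these by a chain of overlapping lifted balls. After cutting $A$ further,
we can choose sets of measure $\mu(A)$ in the successive overlaps whose
projections are disjoint from each other and from $A\cup A'$. Then $w$ is a
product of transpositions, each taking place in one ball. This proves the
claim.

By Rokhlin's lemma, it follows that $\Omega\supset\Aut(M,\mu)$. For
$\alpha\in\pi$, the function equal to $\alpha$ on $A$, to $\alpha^{-1}$ on
$A'$, and to $1$ elsewhere is a product of two transpositions. Given $A$ with
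$\mu(A)\le1/2$, apply this to $r$ equal parts of $A$ with a common set $A'$.
Letting $r\to\infty$ shows that $\Omega$ contains the function equal to
$\alpha$ on $A$ and to $1$ elsewhere. These functions generate $L$.
\end{proof}

As in the proof of Proposition~\ref{prop:aut}, the group $\bI(W)$ has
commuting $\Z/2$-conjugates. By Lemmas~\ref{lem:dense} and~\ref{lem:model},
$\Theta^d$ is injective. Moreover, it is bijective if $\bI(\tG)$ is acyclic.

\section{Isotopies with small support}\label{sec:small}

In this section and the next, $n\ge3$ and $n\ne4$.

Let $U=(U_a)_{a\in I}$ be a family of connected smooth $n$-manifolds without
boundary, each with a finite measure $\mu$ given by a smooth positive
density. Let $\cF$ be a filter on $I$ along which some positive function
tends to zero. We write $\prod_\cF$ for the reduced product, in which
families that agree on a set of $\cF$ are identified. For $g\in G(U_a)$, let
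$|g|$ be the infimum of $\mu(O)/\mu(U_a)$ over the open sets $O$ with
$g\in G(O)$. Define
$$
\bS(U)=\Bigl\{(g_a)\in\prod\nolimits_\cF G(U_a):\ \lim_\cF|g_a|=0\Bigr\}.
$$
A product of such groups is again one: take the disjoint union of the index
sets, with the filter of sets that are large in each part.

\begin{proposition}\label{prop:small}
The groups $\bS(U)$ form an acyclic class.
\end{proposition}

\emph{Handlebodies.}
A \emph{$j$-handlebody} $V\subset U_a$ is the interior of a compact connected
smooth submanifold of codimension zero built from handles of index at most
$j$, where $j\le n-1$. An \emph{enlargement} $V^+$ of $V$ is obtained by
adding an outer collar. It can be given any measure strictly between $\mu(V)$
and $\mu(U_a)$, by Moser's theorem applied in each component of
$U_a\setminus\overline V$.

\begin{lemma}\label{lem:displace}
Let $V$ be a $j$-handlebody with $2j<n$, and let $\mu(V^+)>(r+1)\mu(V)$.
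Then there is $t\in G(V^+)$ such that $V,tV,\ldots,t^rV$ are pairwise
disjoint.
\end{lemma}
\begin{proof}
Choose an intermediate enlargement $V_1$ and a spine $Y\subset V$ of
dimension at most $j$. We can compress $\overline V_1$ into any neighborhood
of $Y$. We can push $Y$ off itself, since $2j<n$. Finally, we can push any
compact subset of $V_1\setminus Y$ into $V_1\setminus\overline V$. This gives
$t_0\in\cD(V^+)$ with $t_0\overline V_1\subset V_1\setminus\overline V$; compare
\cite{BIP}. The sets $t_0^i\overline V$, $i\ge0$, are then pairwise disjoint.
Their boundaries are connected, since $j\le n-2$, so removing finitely many of
them leaves $V^+$ connected.

Choose a good measure $\nu$ on $V^+$ of mass $\mu(V^+)$ that equals $\mu$ near
$\partial V^+$ and equals $(t_0^i)_*\mu$ near $t_0^i\overline V$ for
$0\le i\le r$. By (H1) in the complement of $\bigcup_{i=1}^rt_0^i\overline V$,
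there is $e$ supported in this complement such that $et_0$ preserves $\nu$. By
(H1) again, there is $k\in\cH(V^+\setminus\overline V)$ with $k_*\nu=\mu$. Take
$t=ket_0k^{-1}$.
\end{proof}

\emph{Removing intersections.}
Let $1\le m\le n/2$. A family $\cO$ of open subsets of a manifold $V$ is
\emph{absorbing} if, for each $A\in\cO$ and each smooth closed disc $\Delta$
of dimension less than $n-m$, some member of $\cO$ contains $A\cup\Delta$.
The next lemma adapts the method of \cite{BIP,Tsuboi}.

\begin{lemma}\label{lem:whitney}
Let $O\subset V$ be open, and let $P,Q$ be transverse, properly embedded
smooth $m$-submanifolds of $O$. Let $h\in\cD(O)$ satisfy $hP\cap Q=\emptyset$.
If $\cO$ is absorbing and $A\in\cO$, then there are $A'\in\cO$ containing $A$
and $w\in G(A'\cap O)$ such that
$$
h^{-1}\in\cH(O\setminus P)\,w\,\cH(O\setminus Q).
$$
\end{lemma}
\begin{proof}
For a properly embedded submanifold $Y$, let $\cK_Y$ be the group of time-one
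maps of compactly supported smooth isotopies of $O$ that preserve $Y$. If $Z$
is closed and disjoint from $Y$, cutting off the generating vector field gives
\begin{equation}\label{eq:cutoff}
\cK_Y\subset\cD(O\setminus Y)\cD(O\setminus Z)\cap
\cD(O\setminus Z)\cD(O\setminus Y).
\end{equation}

Choose a generic smooth isotopy $k_\tau$ from the identity to $h^{-1}$. Then
$k_\tau Q$ is transverse to $P$ except at finitely many times. There are no
exceptional times if $2m<n-1$. Otherwise put $l=2m+1-n\in\{0,1\}$. At an
exceptional time $\tau_0$, transversality fails at one point. Near it, up to
an isotopy preserving $P$, there are coordinates
$(x,y,z,v)\in\R^l\times\R^{m-l}\times\R^{m-l}\times\R$ in which
$$
P=\{z=0,\ v=0\},\qquad k_\tau Q=\{y=0,\ v=|x|^2\pm(\tau-\tau_0)\}.
$$
This is a crossing change if $l=0$, and a finger move or a Whitney move if
$l=1$.

By isotopy extension, the double coset $\cK_Pk_\tau\cK_Q$ is constant between
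exceptional times. Let $k$ be the value of $k_\tau$ just before $\tau_0$.
Across $\tau_0$ the double coset becomes that of $fk$, where $f$ is a cut-off
translation in the $v$-direction. A cut-off contraction of the coordinates
$(y,z)$ preserves both $P$ and $kQ$, so conjugating $f$ by it does not change
the double coset of $fk$. Hence the isotopy defining $f$ can be supported in
any neighborhood of a fixed disc $\Delta\subset\{y=z=0\}$. We have
$\dim\Delta=l+1<n-m$, since $l=1$ forces $n=2m\ge6$.

We show by induction that each of these double cosets contains a smooth
$w\in G(A'\cap O)$, for some $A'\in\cO$ containing $A$. Initially $w=1$.
Suppose that $k=pwq$ with $p\in\cK_P$ and $q\in\cK_Q$. Enlarge $A'$ within
$\cO$ so that it contains $p^{-1}\Delta$. Then choose $f$ so that
$f'=p^{-1}fp$ lies in $\cD(A'\cap O)$. The new double coset is that of $f'w$.

The isotopy of the submanifold $wQ$ given by $f'$ is also induced by a
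measure-preserving smooth isotopy supported in $A'\cap O$. Indeed, the
codimension is at least two. In local volume coordinates with normal
coordinates $r_1,r_2,\ldots$, a normal field $\varphi\,\partial_{r_1}$ has the
divergence-free extension
$\partial_{r_2}(r_2\varphi)\,\partial_{r_1}-\partial_{r_1}(r_2\varphi)\,
\partial_{r_2}$, and a partition of unity reduces to this case. The time-one
map $w'$ of this isotopy satisfies $w'w\cK_Q=f'w\cK_Q$. This completes the
induction.

Thus $h^{-1}\in\cK_P\cK_{wQ}\,w$, and $wQ$ is disjoint from $P$ because
$h^{-1}Q$ is. Applying \eqref{eq:cutoff} twice gives
$$
\cK_P\cK_{wQ}\subset\cD(O\setminus P)\cK_{wQ}
\subset\cD(O\setminus P)\cD(O\setminus wQ),
$$
and the lemma follows.
\end{proof}

\emph{Actions of free groups.}
Let $V$ be a $j$-handlebody with $n/2\le j\le n-1$. Let $D\subset V$ be the
union of the cocores of its $j$-handles; it has dimension $m=n-j$. Let $D'$ be
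a disjoint parallel system of cocores. A \emph{copy} is a set $kD'$ with
$k\in\cH(V)$, and it is \emph{smooth} if we can take $k\in\cD(V)$. If $Z$ is
$D$ or a smooth copy, then $Z$ is a null set and $V\setminus Z$ is an
increasing union of $(j-1)$-handlebodies.

Let $F$ be a free group with basis $\Sigma$. Its Cayley tree has an edge from
$g$ to $sg$ for each $s\in\Sigma$. All subtrees below contain $1$.

\begin{lemma}\label{lem:tree}
Let $\phi:F\to G(V)$ be a homomorphism and let $T\subset F$ be a finite
subtree. There are homomorphisms $\phi',\psi:F\to G(V)$ and smooth copies
$P_0,P$ such that, for every $s\in\Sigma$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\phi'(s)\in G(V\setminus\phi(T)P_0)\ \phi(s)\ G(V\setminus\phi(T)P_0)$;
\item $\phi'(s)\in G(V\setminus\phi'(T\cap sT)D)\ \psi(s)$;
\item $\psi(s)\in G(V\setminus P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We start with a general position statement. Let $Z=kD'$ be a copy, let $Y$ be
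a closed set disjoint from $Z$, and let $u\in G(V)$.

\begin{enumerate}
\item[(GP)] There is $b\in\cH(V\setminus Y)$ such that $u^{-1}bZ$ is a smooth
copy transverse to $D$, or to any given smooth closed disc.
\end{enumerate}

To see this, use (H4) to approximate $u^{-1}k$ by $k'\in\cD(V)$ with $k'D'$
transverse as required. By (H3), $uk'k^{-1}=be$ with $b\in\cH(V\setminus Y)$
and $e\in\cH(V\setminus Z)$. Then $bZ=uk'D'$.

Let $\cO$ be the family of open sets $A$ whose closure misses $\phi(T)Z$ for
some copy $Z$. For every $u\in G(V)$, this family is absorbing for the smooth
structure transported by $u$. Indeed, let $\Delta$ be a disc of dimension less
than $n-m$ that is smooth in this structure. By (GP), we can move $Z$ off the
discs $\phi(g)^{-1}\Delta$, $g\in T$, one after another, keeping it off the
earlier discs and off $\phi(T)^{-1}\overline A$. Then we add to $A$ a small
neighborhood of $\Delta$.

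We now grow a subtree $T'\subset T$ one leaf at a time. We maintain a
homomorphism $\phi'$, a copy $P$ and a set $A\in\cO$ with the following
properties, where $s\in\Sigma^{\pm1}$ and $R_s=\phi'(T'\cap sT')D$:
\begin{enumerate}[label=(\alph*)]
\item $P\cap\phi'(T')D=\emptyset$;
\item $\phi'(s)\in\cH(V\setminus R_s)\,\cH(V\setminus P)$;
\item $\phi'(s)\in G(A)\,\phi(s)\,G(A)$.
\end{enumerate}
For $T'=\{1\}$, take $\phi'=\phi$, $P=D'$ and $A=\emptyset$.

Write $g=\phi'(s)=hp$ as in (b). Then $g^{-1}=(g^{-1}h^{-1}g)\,p^{-1}$ and
$g^{-1}R_s=R_{s^{-1}}$. So (b) for $s$ implies (b) for $s^{-1}$. For
$b\in\cH(V\setminus\phi'(T')D)$ we also have
$$
g=(gbg^{-1})hb^{-1}\cdot bpb^{-1}.
$$
So (a) and (b) remain true when $P$ is replaced by $bP$.

Let $t=st_0$ be the new leaf, with $t_0\in T'$. Put $u=\phi'(t)$, $Q=uD$ and
$O=V\setminus R_s$. We use the smooth structure transported by $u$, in which
$Q$ and $\mu$ are smooth. By (GP), we may assume that $P$ is smooth and
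transverse to $Q$. Write $\phi'(s)=hp$ as in (b). The set $hP=\phi'(s)P$
misses $Q$, by (a). Approximate $h$ by $h'\in\cD(O)$. By (H3),
$h'h^{-1}\in\cH(O\setminus Q)\cH(O\setminus hP)$, that is,
$h'\in\cH(O\setminus Q)\,h\,\cH(O\setminus P)$. Lemma~\ref{lem:whitney},
applied to $h'$, therefore gives a larger $A\in\cO$ and a factorization
$$
h^{-1}=ewq,\qquad e\in\cH(O\setminus P),\quad w\in G(A\cap O),\quad
q\in\cH(O\setminus Q).
$$

Replace $\phi'(s)$ by $w\phi'(s)$, and keep the other basis elements
unchanged. This preserves (c). Since $w$ fixes $R_s$, the sets $\phi'(g)D$
with $g\in T'$ do not change. The new set $\phi'(t)D$ is $wQ=e^{-1}h^{-1}Q$,
which misses $P$. This gives (a). As $t$ is a leaf, only $R_s$ and
$R_{s^{-1}}$ grow, and $R_s$ becomes $R_s\cup wQ$. Thus (b) follows from
$$
whp=(wq^{-1}w^{-1})(e^{-1}p).
$$

When $T'=T$, use (GP) with $u=1$ to make smooth both $P$ and a copy $P_0$
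witnessing that $A\in\cO$. Then (c) gives (i). For $s\in\Sigma$, write
$\phi'(s)=hp$ as in (b). The measure $p_*\mu=(h^{-1})_*\mu$ agrees with $\mu$
outside a compact subset of the connected manifold $V\setminus(P\cup R_s)$. By
(H1), there is $e\in\cH(V\setminus(P\cup R_s))$ such that $ep$ preserves
$\mu$. Then $\psi(s)=ep$ satisfies (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Let $d\ge2$, and assume that the class is $(d-1)$-acyclic. Call a family
$V=(V_a)$ of $j$-handlebodies $V_a\subset U_a$ \emph{small} if
$\lim_\cF\mu(V_a)/\mu(U_a)=0$. For such a family, choose enlargements with
$\mu(V_a^+)^2=\mu(V_a)\mu(U_a)$. Then $V^+$ is small and
$\lim_\cF\mu(V_a)/\mu(V_a^+)=0$. Abbreviate $\prod_\cF G(V_a)$ to $G_\cF(V)$.
We prove the following statement by induction on $j$.

\begin{enumerate}
\item[$(*_j)$] For all $U$ and $\cF$, and every small family $V$ of
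$j$-handlebodies, the restriction $\Hb^d(\bS(U))\to\Hb^d(G_\cF(V))$ is zero.
\end{enumerate}

This suffices. Every finitely generated subgroup of $\bS(U)$ lies in
$G_\cF(V)$ for a small family of $(n-1)$-handlebodies: take neighborhoods of
the supports of the isotopies and connect them by thin tubes. Hence
$(*_{n-1})$, (U) and (L) give $\Hb^d(\bS(U))=0$.

Suppose that $2j<n$. Apply Lemma~\ref{lem:displace} with $r=r_a\to\infty$. It
shows that the union of the groups
$G_\cF(V)\subset G_\cF(V^+)\subset G_\cF(V^{++})\subset\cdots$ has commuting
$\Z$-conjugates. This proves $(*_j)$.

Now let $2j\ge n$, assume $(*_{j-1})$, and let $c$ be a bounded $d$-cocycle on
$\bS(U)$. Choose a free group $F$ and an epimorphism
$\phi:F\to\prod_aG(V_a)$. For each finite subtree $T$, apply
Lemma~\ref{lem:tree} in every coordinate $a$. We obtain homomorphisms
$\phi'_T,\psi_T$ and families $P_{0,T},P_T$. Let $\varpi$ be an ultrafilter on
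the set of finite subtrees that contains the tails. The families $(\phi)$,
$(\phi'_T)$ and $(\psi_T)$ define homomorphisms
$$
\Phi,\Phi',\Psi:F\longrightarrow\bS(U)^\varpi.
$$
By Lemma~\ref{lem:epi}, it is enough to show that $\Phi^*[c^\varpi]=0$.

For each $T$, let $Z_T$ be one of the families $P_{0,T}$, $D$, $P_T$, extended
as a product over the collars of $V^+$. The group $G_\cF(V^+\setminus Z_T)$ is
a directed union of groups to which $(*_{j-1})$ applies. By (U) and the proof
of (L), $c$ has a primitive on it whose norm is bounded independently of $T$.
Hence
\begin{equation}\label{eq:vanish}
[c^\varpi]\ \text{ restricts to zero on }\
\prod\nolimits_\varpi G_\cF(V^+\setminus Z_T).
\end{equation}
In particular, $\Psi^*[c^\varpi]=0$ by Lemma~\ref{lem:tree}(iii).

Now let $(\chi_T,Z_T)$ be either $(\phi,P_{0,T})$ or $(\phi'_T,D)$, and let
$\chi$ be $\Phi$ or $\Phi'$ accordingly. An \emph{exhaustion} is a family
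$E=(E_T)$ of finite subsets of $F$ such that each $g\in F$ belongs to $E_T$
for $\varpi$-almost all $T$. Put
$$
N=\bigcup_E\ \prod\nolimits_\varpi\bS\bigl(V^+\setminus\chi_T(E_T)Z_T\bigr)
\ \le\ \bS(U)^\varpi.
$$
The removed sets are closed null sets of dimension at most $n-2$, so their
complements in $V_a^+$ are connected and have full measure. Exhaustions are
closed under intersection, so the union is directed. By the hypothesis on $d$
and Lemma~\ref{lem:classes}(a), $N$ is $(d-1)$-acyclic. Exhaustions are closed
under left translation, so $\chi(F)$ normalizes $N$. By \eqref{eq:vanish},
$[c^\varpi]$ restricts to zero on $N$.

By \eqref{eq:exact}, the pullback of $[c^\varpi]$ to $N\rtimes F$ under
$(x,g)\mapsto x\chi(g)$ comes from $F$. It therefore has the same pullback
under all sections $F\to N\rtimes F$. Since $F$ is free, this means that
$\chi^*[c^\varpi]=\chi_1^*[c^\varpi]$ for every homomorphism $\chi_1$ with
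$\chi_1(s)\in N\chi(s)$ for all $s\in\Sigma$.

Since $\mu(V_a)/\mu(V_a^+)\to0$, the group $N$ contains
$\prod_\varpi G_\cF(V\setminus\chi_T(E_T)Z_T)$ for every exhaustion $E$. Use
Lemma~\ref{lem:tree}(i) with $E_T=T$, and Lemma~\ref{lem:tree}(ii) with
$E_T=T\cap sT$. We obtain
$$
\Phi^*[c^\varpi]=(\Phi')^*[c^\varpi]=\Psi^*[c^\varpi]=0.
$$
This proves $(*_j)$.
\end{proof}

\section{Proof of surjectivity in Theorem 1}\label{sec:onto}

An element of $\bI(\tG)$ moves a set of small measure, but this set may be
dense. We first treat elements whose closed support is small, and then the
quotient by them.

\emph{Complements of balls.}

\begin{lemma}\label{lem:commutator}
Let $O$ be a connected $n$-manifold, and let $O'$ be the complement of
finitely many disjoint closed smooth balls $B_i$. Let $g,h$ be homeomorphisms
with compact support in $O'$. Suppose that $g$ is the time-one map of a
compactly supported isotopy of $O$ under which the centers $x_i$ of the balls
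trace null-homotopic loops. Then $[g,h]\in\cH(O')$.
\end{lemma}
\begin{proof}
Since $n\ge3$, the ordered configuration space of $r$ points in $O$ has
fundamental group $\pi_1(O)^r$. So we may change the isotopy to one that fixes
the centers. By isotopy extension \cite{EK}, $g=\tau g'$, where
$g'\in\cH(O\setminus\{x_i\})$ and $\tau$ has compact support in
$\bigcup_i(\Int B_i\setminus x_i)$. Conjugate by a radial homeomorphism
$O\setminus\{x_i\}\to O'$ that is the identity outside slightly larger balls,
chosen disjoint from the supports of $g$ and $h$. This does not change $g$. It
turns $g'$ into an element of $\cH(O')$, and $\tau$ into an element commuting
with $h$. Since $\cH(O')$ is normal in the group of homeomorphisms of $O'$,
the lemma follows.
\end{proof}

\emph{Germs along Cantor sets.}
Call a compact set $C\subset M$ a \emph{dust} if, for every $\eps>0$, it lies
in the interior of a finite disjoint union of closed smooth balls of diameter
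less than $\eps$. Products of Cantor sets in disjoint charts give dusts of
measure arbitrarily close to one, and closed subsets of dusts are dusts. So
every Borel set contains a dust of almost the same measure.

Let $\mathcal G(C)$ be the group of germs along $C$ of measure-preserving
homeomorphisms between neighborhoods of $C$ that fix each point of $C$ and
preserve the local orientation there.

\begin{lemma}\label{lem:germs}
The groups $\mathcal G(C)$ form an acyclic class.
\end{lemma}
\begin{proof}
Fix $d$ and a finite set $E$ of representatives of germs. Choose neighborhoods
$N_1\supset N_2\supset\cdots$ of $C$ with $N_{j+1}\subset\Int N_j$. Each $N_j$
is a finite disjoint union of closed smooth balls that meet $C$ and have
diameter less than $1/j$. We take $N_1$ so small that the maps $g$ and
$g^{-1}g'$, for $g,g'\in E$, are defined near it. We take $N_{j+1}$ so small
that, for every component $B$ of $N_j$ and all $g,g'\in E$,
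\begin{equation}\label{eq:sparse}
g^{-1}g'(N_{j+1}\cap B)\subset\Int B,\qquad
\mu(N_{j+1}\setminus C)\le\mu(B\setminus C)/j.
\end{equation}

For an infinite set $S\subset\N$, let $K_S$ be the group of germs $h$ that are
the identity near $\partial N_j$ for all large $j\in S$ and satisfy
$$
\max_B\frac{\mu(\supp h\cap(B\setminus C))}{\mu(B\setminus C)}
\longrightarrow0\qquad(j\to\infty,\ j\in S),
$$
where $B$ runs over the components of $N_j$. Then
$K_S\cap K_{S'}=K_{S\cup S'}$.

For consecutive $j<j'$ in $S$ and a component $B$ of $N_j$, put
$U_B=\Int B\setminus N_{j'}$. Give this countable family $U$ the cofinite
filter. An element of $K_S$ preserves almost every $B$. Conversely, compactly
supported homeomorphisms of the sets $U_B$ fit together to a homeomorphism
fixing $C$, because the diameters tend to zero. By \eqref{eq:sparse}, $K_S$ is
therefore the group of families of compactly supported measure-preserving
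homeomorphisms $h_B$ of $U_B$ with $\mu(\supp h_B)/\mu(U_B)\to0$, modulo
finitely many coordinates. In particular, $K_S\supset\bS(U)$.

Given $g,h\in K_S$, choose finitely many disjoint closed balls in each $U_B$,
away from the two supports, whose relative measure tends to one. By
Alexander's trick, Lemma~\ref{lem:commutator} applies with $O=\Int B$. It
gives $[g,h]\in\bS(U)$. By Proposition~\ref{prop:small} and
Lemma~\ref{lem:classes}(b), the groups $K_S$ belong to an acyclic class.

Take $H_i=K_{S_i}$, where $S_i=\{2j:j\equiv i\bmod(d+1)\}$. Let
$g_0,\ldots,g_d\in E$, and extend this sequence periodically. By
\eqref{eq:sparse} and (H2), there is $u_j\in G(\Int N_{2j+1})$ equal to
$g_j^{-1}g_{j+1}$ near $N_{2j+2}$. The maps $u_l$ with $l\ge j$ preserve each
component of $N_{2j}$. Hence $g_1u_1u_2\cdots u_j$ converges to a
homeomorphism that defines a germ $v\in\mathcal G(C)$. It equals $g_j$ near
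$N_{2j}\setminus\Int N_{2j+1}$. By \eqref{eq:sparse}, $g_i^{-1}v\in H_i$ for
all $i$. Now apply Lemma~\ref{lem:classes}(c).
\end{proof}

\emph{The infinitesimal subgroup.}
For $g\in\tG$, let $\Fix g\subset M$ be the image of its fixed set in
$\widetilde M$. Then $\bI(\tG)$ is defined by $\lim_\omega\mu(\Fix g_k)=1$.
Let $\mathbf J$ be the normal subgroup defined by
$\lim_\omega\mu(\Int\Fix g_k)=1$.

Nontrivial deck transformations have no fixed points, so $\mathbf J$ embeds in
$\cG^\omega$. Its image contains $\bS(M)$, formed from the constant family $M$
and the filter $\omega$. Given $g,h\in\mathbf J$, choose finitely many
disjoint closed balls in $\Int\Fix g_k\cap\Int\Fix h_k$ whose total measure
tends to one. Their centers trace null-homotopic loops under the isotopy
defining $g_k$. Lemma~\ref{lem:commutator} gives $[g,h]\in\bS(M)$. Thus
$\mathbf J$ is acyclic, by Proposition~\ref{prop:small} and
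Lemma~\ref{lem:classes}(b).

Sequences of dusts $(C_k)$ with $\lim_\omega\mu(C_k)=1$ are directed by
reverse inclusion. Taking germs along dusts $C_k\subset\Fix g_k$ defines a
homomorphism
$$
\bI(\tG)\longrightarrow\varinjlim_{(C_k)}\ \prod\nolimits_\omega\mathcal G(C_k)
$$
with kernel $\mathbf J$. It is onto, because by (H2) every germ extends to a
homeomorphism supported in a disjoint union of balls, and the
sheet-preserving lift of this extension fixes the points over $C_k$. The
target is acyclic by Lemmas~\ref{lem:germs} and~\ref{lem:classes}(a). By
\eqref{eq:exact}, $\bI(\tG)$ is acyclic. As noted at the end of
Section~\ref{sec:model}, this proves Theorem~\ref{thm:main}. \qed

\section{Proofs of Corollary 2 and Theorem 3}\label{sec:low}

For $q\in\{2,3\}$ and any groups $K,K'$, the projections give
\begin{equation}\label{eq:kunneth}
\Hb^q(K\times K')=\Hb^q(K)\oplus\Hb^q(K').
\end{equation}
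This follows from the Hochschild--Serre spectral sequence
\cite[Section~12]{Monod}, because $\Hb^2(K')$ is a Banach space \cite{MM} and
$\Hb^1$ vanishes for trivial Banach coefficients. We identify $\pi$ with the
constant functions in $L\subset W$. The one-point transfer, followed by
restriction to $\pi$, is the identity.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:model}, we may replace $\cG$ by
$W$. The group $L$ is a directed union of finite powers of $\pi$. If $\pi$ is
amenable, then so is $L$, and (i) follows from \eqref{eq:exact} and
Proposition~\ref{prop:aut}.

For (ii), it suffices to show that a class $u\in\Hb^2(W)$ vanishing on $\pi$
is zero. For a Borel set $A\subset M$, let $u(A)\in\Hb^2(\pi)$ be the pullback
of $u$ under the map that sends $\alpha$ to the function equal to $\alpha$ on
$A$ and to $1$ elsewhere. By conjugation invariance, $u(A)$ depends only on
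$\mu(A)$. It is bounded in norm, and it is additive by \eqref{eq:kunneth}.
Hence $u(A)=\mu(A)u(M)=0$. By \eqref{eq:kunneth} again, $u$ vanishes on each of
the finite powers of $\pi$ exhausting $L$. A bounded primitive of a
$2$-cocycle $c$ has norm at most $\norm c$, so $u$ vanishes on $L$ by (L).
Finally, $u=0$ by \eqref{eq:exact} and Proposition~\ref{prop:aut}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $\mathcal V$ be the space of finitely supported real sequences, with the
$\ell^1$-norm and standard basis $e_i$. Ribe's function \cite{Ribe}
$$
R(x)=\sum_ix_i\log|x_i|-\Bigl(\sum_ix_i\Bigr)\log\Bigl|\sum_ix_i\Bigr|
$$
satisfies $R(tx)=tR(x)$ for $t\in\R$ and, for an absolute constant $C$,
\begin{equation}\label{eq:ribe}
|R(x+y)-R(x)-R(y)|\le C(\norm x+\norm y).
\end{equation}

Let $p_i$ be the $i$th prime, and let $F_2=\langle a,b\rangle$ be
hyperbolically embedded in $\pi$. Following Rolli \cite{Rolli}, define
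$q:F_2\to\mathcal V$ as a sum over the syllables of a reduced word. A syllable
$a^{\pm p_i}$ contributes $\pm e_i$, and all other syllables contribute zero.
This is an antisymmetric quasimorphism. By \cite[Theorem~4.2]{HO}, it extends
to a quasimorphism $q:\pi\to\mathcal V$. View $\beta=\delta q$ as a bounded
function on $\pi^3/\pi$, and put
$$
\eta(\nu)=R\Bigl(\int\beta\dd\nu\Bigr)-\int R\circ\beta\dd\nu
\qquad(\nu\in\cP_2(\pi)).
$$
Since $\delta\beta=0$, inequality \eqref{eq:ribe} shows that $\delta\eta$ is
bounded. It also shows that $\eta$ is bounded on measures with at most $k$
atoms, for each $k$. On Dirac measures $\eta$ vanishes.

We claim that $[\delta\eta]\ne0$ in $PH_b^3(\pi)$. Suppose that
$\delta\eta=\delta\eta'$ with $\eta'$ bounded. Embed $\pi^k$ in $L$ using a
partition of $M$ into $k$ sets of equal measure. Then $\eta-\eta'$ gives a
bounded $2$-cocycle $\zeta$ on $\pi^k$ that is invariant under permutations of
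the factors. By \eqref{eq:kunneth},
$[\zeta]=\frac1k\sum_i\operatorname{pr}_i^*u$, where $u$ is the restriction of
$[\zeta]$ to the diagonal. There $\zeta=-\eta'$, so
$\norm{[\zeta]}\le\norm u\le\norm{\eta'}$.

Define $\rho=(\rho_1,\ldots,\rho_k):F_2\to\pi^k$ by $\rho_i(a)=a^{p_i}$ and
$\rho_i(b)=b$. Then $q\rho_i=q_0e_i$, where $q_0$ is the signed count of the
syllables $a^{\pm1}$. Hence $\rho^*\eta=-(\log k)\,\delta q_0$, and therefore
$$
(\log k)\norm{[\delta q_0]}\le2\norm{\eta'}\qquad\text{for all }k.
$$
The homogenization of $q_0$ vanishes on $a$ and $b$ but not on $ab$. So
$[\delta q_0]\ne0$, and its norm is positive \cite{MM}. This contradiction
proves the claim.

By \eqref{eq:kunneth}, every sum of product transfers in degree three equals
$\Gamma_{b,1}^3[c]$ for some bounded cocycle $c$ on $\pi$. Suppose that
$\Theta^3[\delta\eta]$ has this form. Since $\Theta^3$ is injective,
$\delta\eta$ is cohomologous to $\nu\mapsto\int c\dd\nu$. Restriction to Dirac
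measures gives $[c]=0$. Then $[\delta\eta]=0$, contrary to the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} S. Alpern and V. S. Prasad, \emph{Typical dynamics of volume
preserving homeomorphisms}, Cambridge Tracts in Math. 139, 2000.

\bibitem{Bouarich} A. Bouarich, Suites exactes en cohomologie born\'ee
r\'eelle des groupes discrets, \emph{C. R. Acad. Sci. Paris} 320 (1995).

\bibitem{B1} M. Brandenbursky, Bounded cohomology of transformation groups in
all degrees, arXiv:2610.11327.

\bibitem{B2} M. Brandenbursky, Exact bounded cohomology of measure-preserving
homeomorphism groups of nonorientable hyperbolic manifolds, arXiv:2610.32475.

\bibitem{BM} M. Brandenbursky and M. Marcinkowski, Bounded cohomology of
transformation groups, \emph{Math. Ann.} 382 (2022).

\bibitem{BIP} D. Burago, S. Ivanov and L. Polterovich, Conjugation-invariant
norms on groups of geometric origin, \emph{Adv. Stud. Pure Math.} 52 (2008).

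\bibitem{CFLM} C. Campagnolo, F. Fournier-Facio, Y. Lodha and M. Moraschini,
An algebraic criterion for the vanishing of bounded cohomology,
arXiv:2311.16259.

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded
subgroups and rotating families in groups acting on hyperbolic spaces,
\emph{Mem. Amer. Math. Soc.} 245 (2017).

\bibitem{EK} R. D. Edwards and R. C. Kirby, Deformations of spaces of
imbeddings, \emph{Ann. of Math.} 93 (1971).

\bibitem{Ellis} R. Ellis, \emph{Lectures on topological dynamics}, Benjamin,
1969.

\bibitem{Fathi} A. Fathi, Structure of the group of homeomorphisms preserving
a good measure on a compact manifold, \emph{Ann. Sci. \'Ecole Norm. Sup.} 13
(1980).

\bibitem{FMN} F. Fournier-Facio, N. Monod and S. Nariman, The bounded
cohomology of transformation groups of Euclidean spaces and discs, with an
appendix by A. Kupers, arXiv:2405.20395.

\bibitem{GG} J.-M. Gambaudo and \'E. Ghys, Commutators and diffeomorphisms of
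surfaces, \emph{Ergodic Theory Dynam. Systems} 24 (2004).

\bibitem{Gromov} M. Gromov, Volume and bounded cohomology, \emph{Publ. Math.
IH\'ES} 56 (1982).

\bibitem{Hall} P. Hall, Some constructions for locally finite groups,
\emph{J. London Math. Soc.} 34 (1959).

\bibitem{HO} M. Hull and D. Osin, Induced quasicocycles on groups with
hyperbolically embedded subgroups, \emph{Algebr. Geom. Topol.} 13 (2013).

\bibitem{Kimura} M. Kimura, Gambaudo--Ghys construction on bounded cohomology,
\emph{J. Math. Soc. Japan} 77 (2025).

\bibitem{Kirby} R. C. Kirby, Stable homeomorphisms and the annulus conjecture,
\emph{Ann. of Math.} 89 (1969).

\bibitem{MM} S. Matsumoto and S. Morita, Bounded cohomology of certain groups
of homeomorphisms, \emph{Proc. Amer. Math. Soc.} 94 (1985).

\bibitem{Moise} E. E. Moise, Affine structures in $3$-manifolds. V,
\emph{Ann. of Math.} 56 (1952).

\bibitem{Monod} N. Monod, \emph{Continuous bounded cohomology of locally
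compact groups}, Lecture Notes in Math. 1758, 2001.

\bibitem{MN} N. Monod and S. Nariman, Bounded and unbounded cohomology of
homeomorphism and diffeomorphism groups, \emph{Invent. Math.} 232 (2023).

\bibitem{Muller} S. M\"uller, Uniform approximation of homeomorphisms by
diffeomorphisms, \emph{Topology Appl.} 178 (2014); arXiv:0901.1002.

\bibitem{Munkres} J. Munkres, Obstructions to the smoothing of
piecewise-differentiable homeomorphisms, \emph{Ann. of Math.} 72 (1960).

\bibitem{Nitsche} M. Nitsche, Higher-degree bounded cohomology of
transformation groups, preprint, 2021.

\bibitem{OU} J. C. Oxtoby and S. M. Ulam, Measure-preserving homeomorphisms
and metrical transitivity, \emph{Ann. of Math.} 42 (1941).

\bibitem{Polterovich} L. Polterovich, Floer homology, dynamics and groups, in
\emph{Morse theoretic methods in nonlinear analysis and in symplectic
topology}, Springer, 2006.

\bibitem{Ribe} M. Ribe, Examples for the nonlocally convex three space
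problem, \emph{Proc. Amer. Math. Soc.} 73 (1979).

\bibitem{Rolli} P. Rolli, Quasi-morphisms on free groups, arXiv:0911.4234.

\bibitem{Tsuboi} T. Tsuboi, On the uniform perfectness of the groups of
diffeomorphisms of even-dimensional manifolds, \emph{Comment. Math. Helv.} 87
(2012).

\bibitem{White} H. E. White, Jr., The approximation of one-one measurable
transformations by measure preserving homeomorphisms, \emph{Proc. Amer. Math.
Soc.} 44 (1974).

\bibitem{Zhou} Z. Zhou, Bounded cohomology of diffeomorphism groups of higher
dimensional spheres, arXiv:2411.14059.

\end{thebibliography}
\end{document}
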